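\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\cS}{\mathcal{S}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\rho}{\varrho}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\divop}{div}
\renewcommand{\div}{\divop}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator*{\essinf}{ess\,inf}
\newcommand{\loc}{{\rm loc}}

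\begin{document}

\title[Uniqueness for measure data problems]
{Uniqueness for measure data problems with standard and generalized Orlicz growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Dirichlet problem for the $p$-Laplace equation has only one renormalized solution for every finite signed measure. More generally, we obtain uniqueness, comparison and stability for asymptotically homogeneous equations with generalized Orlicz growth. For the double phase equation with $p<n$, uniqueness holds if $q-p<\alpha\frac{p-1}{n-1}$ and may fail if $q-p>\alpha\frac{p-1}{n-1}$.
\end{abstract}

\maketitle

\section{Introduction}

We prove uniqueness and the comparison principle for the problem
\begin{equation}\label{eq:problem}
-\div f(x,\nabla u)=\mu \quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
where $\Omega\subset\Rn$, $n\ge2$, is a bounded open set and $\mu$ is an arbitrary finite signed measure. In particular, $\mu$ may charge sets of capacity zero. Solutions are understood as limits of solutions with bounded data, a class which contains the renormalized solutions. As far as we know, the result is new already for the $p$-Laplacian with $1<p<n$, $p\ne2$. It also covers variable exponent, perturbed variable exponent, double variable exponent, borderline double phase and double phase growth. In the last case we find the threshold at which uniqueness breaks down.

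We first recall the background. Distributional solutions of \eqref{eq:problem} need not be unique even for linear equations \cite{Ser64}, but in that case duality singles out the right one \cite{Sta65}. For equations of $p$-Laplace type, solutions were constructed by approximation in \cite{BocG89,KilM92}. Uniqueness in suitable classes is known if $\mu\in L^1$ \cite{BenBGGPV95}, if $\mu$ vanishes on sets of capacity zero \cite{BocGO96,KilX96}, if $p=n$ \cite{DolHM00,GreIS97}, and for the $p$-Laplacian with a Dirac mass \cite{KicV86}. Dal Maso, Murat, Orsina and Prignet \cite{DalMOP99} introduced renormalized solutions for general measures and proved their existence. They obtained uniqueness under extra assumptions on the difference of two solutions, such as its boundedness, and left the general case open. In nonlinear potential theory the corresponding question is whether a superharmonic function is determined by its Riesz measure and boundary values; see \cite{KilKT11,TruW02}. For generalized Orlicz growth, existence for general measures and uniqueness for diffuse measures can be found in \cite{Chl23}. See also \cite{ChlKLZ26} for recent work on potential theory with Orlicz growth.

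Potentials of singular measures are unbounded. Benyaiche, Harjulehto, H\"ast\"o and Karppinen \cite{BenHHK21} proved the weak Harnack inequality for unbounded supersolutions in $L^s$ under a continuity condition called (A1-$s_*$). Their inequality is the only regularity result that we use in the proof of the main theorem.

Let $f:\Omega\times\Rn\to\Rn$ be a Carath\'eodory function which is odd in the second variable and satisfies
\begin{equation}\label{eq:growth}
\nu\phi(x,|\xi|)\le f(x,\xi)\cdot\xi
\quad\text{and}\quad
|f(x,\xi)|\,|\xi|\le\Lambda\phi(x,|\xi|)
\end{equation}
with $0<\nu\le\Lambda$. The terminology concerning $\phi$ is recalled in Section~\ref{sect:prelim}. We write $I(\xi,\xi'):=(f(x,\xi)-f(x,\xi'))\cdot(\xi-\xi')$ and assume uniform monotonicity in the following form: for every $\epsilon>0$ there is $c_\epsilon$ such that
\begin{equation}\label{eq:mono}
\phi(x,|\xi-\xi'|)+\phi^*(x,|f(x,\xi)-f(x,\xi')|)
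\le \epsilon\,\phi(x,|\xi|+|\xi'|)+c_\epsilon I(\xi,\xi')
\end{equation}
for all $x$, $\xi$ and $\xi'$. This follows from the usual ellipticity conditions on $\partial_\xi f$, see Section~\ref{sect:special}.

We say that $\mu_j\to\mu$ \emph{tightly} if $\mu_j\to\mu$ as distributions, $\sup_j|\mu_j|(\Omega)<\infty$, and $\sup_j|\mu_j|(\Omega\setminus F)$ can be made arbitrarily small by the choice of a compact set $F\subset\Omega$. The positive and negative parts are allowed to cancel in the limit.

\begin{defn}\label{def:solution}
A function $u$ is a \emph{solution} of \eqref{eq:problem} if there are $g_j\in L^\infty(\Omega)$ with $g_j\to\mu$ tightly such that the weak solutions $u_j\in W^{1,\phi}_0(\Omega)$ of $-\div f(x,\nabla u_j)=g_j$ converge to $u$ almost everywhere.
\end{defn}

As in \cite{BenHHK21}, we set $s_*:=\frac{ns}{n+s}$, $\ell(p):=\frac{n(p-1)}{n-p}$ for $p<n$, and $\ell(p):=\infty$ for $p\ge n$. We measure the deviation of $f$ from homogeneity by
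\[
\Delta_P(x,\xi):=\sup_{0\le t\le1}\frac{|f(x,t\xi)-t^{P-1}f(x,\xi)|}{|f(x,\xi)|}.
\]
We say that $f$ satisfies (H-$s_*$) in a ball $D$ if for every $x_0\in D$ there is $P>1$ such that
\[
\Delta_P(x,\xi)\to0
\quad\text{when } x\in D,\ |\xi|\to\infty\text{ and } |x-x_0|^n|\xi|^{s_*}\text{ remains bounded.}
\]
The exponent $P$ need not depend continuously on $x_0$.

\begin{thm}[Uniqueness]\label{thm:main}
Let $\phi$ satisfy {\rm(A0)}, {\rm(aInc)} and {\rm(aDec)}, and let $f$ be odd and satisfy \eqref{eq:growth} and \eqref{eq:mono}. Assume that every point of $\Omega$ is the center of a ball in which {\rm(aInc)$_p$}, {\rm(aDec)$_q$}, {\rm(A1-$s_*$)} and {\rm(H-$s_*$)} hold, where $1<p\le q$ and
\begin{equation}\label{eq:exponents}
\max\{\tfrac np,1\}(q-p)<s<\ell(p).
\end{equation}
The exponents may depend on the ball. Then the following hold.
\begin{enumerate}
\item For every finite signed measure $\mu$, problem \eqref{eq:problem} has exactly one solution $u_\mu$. It satisfies the equation in the sense of distributions.
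\item If $\mu\le\mu'$, then $u_\mu\le u_{\mu'}$.
\item If $\mu_j\to\mu$ tightly, then $u_{\mu_j}\to u_\mu$ in measure.
\end{enumerate}
\end{thm}

The next corollary includes the $p$-Laplacian and its uniformly elliptic versions with measurable coefficients. It is proved in Section~\ref{sect:special}.

\begin{cor}\label{cor:pLaplace}
Let $1<p<\infty$. Suppose that $f$ satisfies \eqref{eq:growth} and \eqref{eq:mono} with $\phi(x,t)=t^p$ and that $f(x,t\xi)=|t|^{p-2}tf(x,\xi)$ for $t\ne0$.
\begin{enumerate}
\item For every finite signed measure, the renormalized solution of \eqref{eq:problem} in the sense of \cite{DalMOP99} is unique.
\item Let $u$ and $v$ be $f$-superharmonic in $\Omega$ with Riesz measures $\mu_u\le\mu_v$. If $u\le v$ outside a compact subset of $\Omega$, then $u\le v$ in $\Omega$.
\end{enumerate}
\end{cor}

The double phase case, treated in Section~\ref{sect:example}, shows where the theory ends.

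\begin{cor}\label{cor:doublePhase}
Let $1<p<n$, $q>p$, $\alpha\in(0,1]$ and $f(x,\xi):=|\xi|^{p-2}\xi+a(x)|\xi|^{q-2}\xi$ with $0\le a\in C^{0,\alpha}(\overline\Omega)$. If
\[
q-p<\alpha\,\frac{p-1}{n-1},
\]
then the conclusions of Theorem~\ref{thm:main} hold. If $q-p>\alpha\frac{p-1}{n-1}$, then there is such a coefficient $a$ in the unit ball for which \eqref{eq:problem} has two different non-negative solutions with the same point mass as datum.
\end{cor}

\begin{rem}
The counter-example satisfies (A1), and it exists for some exponents with $\frac qp<1+\frac\alpha n$. Thus uniqueness may fail although all local minimizers have H\"older continuous gradients \cite{BarCM18}. For $p>n$, the number $\alpha\frac{p-1}{n-1}$ is the threshold for the density of smooth functions \cite{BalDS20,HasO26}. We do not settle the case of equality in Corollary~\ref{cor:doublePhase}.
\end{rem}

\begin{rem}
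In \cite{DalMOP99,HeiKM06} the operator is only assumed to be strictly monotone. In that generality renormalized solutions are not unique, even for homogeneous operators with $p=2$ (Proposition~\ref{prop:strict}). Hence some uniformity such as \eqref{eq:mono} is necessary. We do not know whether (H-$s_*$) can be dropped under the ellipticity conditions of Section~\ref{sect:special}.
\end{rem}

\section{Preliminaries}\label{sect:prelim}

Our reference for generalized Orlicz spaces is \cite{HarH19}. We write $a\lesssim b$ if $a\le Cb$ for a constant $C$. The function $\phi:\Omega\times[0,\infty)\to[0,\infty)$ is a weak $\Phi$-function, $\phi^*(x,t):=\sup_{t'\ge0}(tt'-\phi(x,t'))$ is its conjugate, and $\phi_B^+$ and $\phi_B^-$ are its supremum and infimum over $x\in B$. We use the following conditions.
\begin{itemize}
\item[] (A0): $\phi(x,\beta)\le1\le\phi(x,1/\beta)$ for some $\beta\in(0,1]$ and all $x$.
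\item[] (aInc)$_p$: $\phi(x,\lambda t)\lesssim\lambda^p\phi(x,t)$ for $0<\lambda\le1$.
\item[] (aDec)$_q$: $\phi(x,\lambda t)\lesssim\lambda^q\phi(x,t)$ for $\lambda\ge1$.
\item[] (A1-$s_*$): $\phi_B^+(\beta t)\le\phi_B^-(t)$ for some $\beta\in(0,1]$, all balls $B$ and $1\le t^{s_*}\le1/|B|$.
\end{itemize}
Condition (A1) is the last condition with $\phi_B^-(t)$ in place of $t^{s_*}$. Without a subscript, (aInc) and (aDec) refer to some $p>1$ and some $q<\infty$.

We always assume (A0), (aInc), (aDec), \eqref{eq:growth} and \eqref{eq:mono}. The space $W_0^{1,\phi}(\Omega)$ is the closure of $C_0^\infty(\Omega)$ in $W^{1,\phi}(\Omega)$. It is reflexive and closed under truncation. By the theory of monotone operators, weak solutions with bounded data exist, are unique and obey the comparison principle. We have $\phi^*(x,|f(x,\xi)|)\lesssim\phi(x,|\xi|)$, and $\phi^*$ satisfies (aInc)$_{q'}$ and (aDec)$_{p'}$ \cite[Section~2.4]{HarH19}. Young's inequality therefore gives, for $t\in(0,1]$,
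\begin{equation}\label{eq:young}
ab\lesssim t\phi^*(x,a)+t^{1-q}\phi(x,b)
\quad\text{and}\quad
ab\lesssim t^{1-p'}\phi^*(x,a)+t\phi(x,b).
\end{equation}

Let $D\Subset\Omega$ be a ball of radius at most $1$ in which the local assumptions of Theorem~\ref{thm:main} hold, and set
\[
m:=\frac n{s_*}=1+\frac ns.
\]
Let $B\subset D$ be a ball of radius $r$. We use (A1-$s_*$) for $t\le r^{-m}$, and (aInc)$_p$ and (aDec)$_q$ for larger $t$, to obtain
\begin{equation}\label{eq:A1}
\phi_B^+(t)\lesssim\max\{1,r^mt\}^{q-p}\phi_B^-(t)\quad\text{for }t\ge1.
\end{equation}
Both $\phi_B^-$ and $(\phi_B^-)^{1/p}$ are comparable to convex functions \cite[Lemma~2.2.1]{HarH19}, so Jensen's inequality holds for them up to a constant.

A function $u\in W^{1,\phi}_\loc$ is a \emph{supersolution} if $\int f(x,\nabla u)\cdot\nabla h\,dx\ge0$ for all non-negative $h\in W^{1,\phi}$ with compact support. We need the following part of the main theorem of \cite{BenHHK21}. For $\phi(x,t)=t^p$ it is classical \cite{HeiKM06}.

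\begin{thm}[The weak Harnack inequality]\label{thm:harnack}
Let $\phi$ satisfy {\rm(A0)}, {\rm(aInc)$_p$}, {\rm(aDec)$_q$} and {\rm(A1-$s_*$)} in $D$, where $1<p\le q$, $s>0$ and $s\ge q-p$. Let $u\ge0$ be a supersolution in $D$ with $\|u\|_{L^s(D)}\le d$. There are $\ell_0,C>0$, depending only on $d$ and the structure constants, such that
\[
\Big(\fint_{B_{2R}}u^{\ell_0}\,dx\Big)^{1/\ell_0}\le C\big(\essinf_{B_R}u+R\big)
\quad\text{whenever }B_{4R}\subset D.
\]
\end{thm}

We will mollify with a variable radius. Let $\omega$ be a standard mollifier in the unit ball, let $\rho\ge0$ be $\frac14$-Lipschitz, and let $z\in W^{1,1}(D)$ be bounded. In open sets where $B(x,\rho(x))\subset D$ we define
\[
z_\rho(x):=\int z(x+\rho(x)y)\,\omega(y)\,dy.
\]
The maps $x\mapsto x+\rho(x)y$, $|y|\le1$, are uniformly bi-Lipschitz. Hence $z_\rho\in W^{1,1}$, and averaging over the balls $B(x,\rho(x))$ is bounded in $L^1$. Almost everywhere in $\{\rho=0\}$ we have $z_\rho=z$ and $\nabla z_\rho=\nabla z$. In $\{\rho>0\}$ we may differentiate either the kernel or $z$, which gives
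\begin{equation}\label{eq:moll}
|\nabla z_\rho(x)|\lesssim\min\Big\{\frac{\|z\|_\infty}{\rho(x)},\ \fint_{B(x,\rho(x))}|\nabla z|\,dy\Big\}.
\end{equation}
By \eqref{eq:A1} and Jensen's inequality it follows that
\begin{equation}\label{eq:mollModular}
\phi(x,|\nabla z_\rho(x)|)\lesssim1+\fint_{B(x,\rho(x))}\phi(y,|\nabla z|)\,dy
\quad\text{if }\|z\|_\infty\lesssim\rho(x)^{-n/s}.
\end{equation}
In particular, if $h\in W^{1,\phi}$ is bounded and compactly supported in $D$, then its ordinary mollifications $h_r$ converge to $h$ in $W^{1,\phi}$. So smooth test functions suffice in the definition of supersolutions.

Let $T_k(t):=\max\{-k,\min\{t,k\}\}$. If all truncations of $u$ are Sobolev functions, then $\nabla u$ is defined by $\nabla T_ku=\chi_{\{|u|<k\}}\nabla u$, and we write $\sigma_u:=f(x,\nabla u)$.

\begin{defn}
An almost everywhere finite function $u$ belongs to $\cS$ if $T_ku\in W^{1,\phi}(\Omega)$ and
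\begin{equation}\label{eq:energy}
\int_\Omega\phi(x,|\nabla T_ku|)\,dx\lesssim k\quad\text{for all }k\ge1,
\end{equation}
$\sigma_u\in L^1_\loc(\Omega)$, and the distribution $\mu_u:=-\div\sigma_u$ is a finite measure.
\end{defn}

Suppose that \eqref{eq:energy} holds and that $k$ is so large that $|\{|u|>k/2\}|\le|D|/2$. The Sobolev--Poincar\'e inequality for $(|T_ku|-k/2)_+$ gives
\begin{equation}\label{eq:weakType}
|D\cap\{|u|>k\}|\lesssim k^{-\ell}\quad\text{for every }\ell<\ell(p).
\end{equation}
In particular, $u\in L^s(D)$. We end the section with a compactness lemma, whose proof follows \cite{BenBGGPV95,BocG89}.

\begin{lem}\label{lem:compact}
Let $u_j\in W^{1,\phi}_0(\Omega)$ be weak solutions with bounded data $g_j\to\mu$ tightly. For a subsequence, $u_j\to u$ and $\nabla u_j\to\nabla u$ almost everywhere, where $T_ku\in W_0^{1,\phi}(\Omega)$ and \eqref{eq:energy} holds. Under the assumptions of Theorem~\ref{thm:main}, we also have $u\in\cS$, $\mu_u=\mu$ and
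\begin{equation}\label{eq:tight}
\inf_{F\subset\Omega\text{ compact}}\ \limsup_{k\to\infty}\frac1k\int_{\Omega\setminus F}\phi(x,|\nabla T_ku|)\,dx=0.
\end{equation}
\end{lem}

\begin{proof}
The test function $T_ku_j$ gives \eqref{eq:energy} for $u_j$, uniformly in $j$. By the Poincar\'e inequality, $\sup_j|\{|u_j|\ge k\}|\to0$ as $k\to\infty$. Rellich's theorem yields a subsequence with $u_j\to u$ almost everywhere and $T_ku_j\rightharpoonup T_ku$ in $W_0^{1,\phi}(\Omega)$. We test the difference of two equations with $T_t(u_i-u_j)$ and use \eqref{eq:mono}:
\[
\int_{\{|u_i-u_j|<t,\ |u_i|<k,\ |u_j|<k\}}\phi(x,|\nabla u_i-\nabla u_j|)\,dx\lesssim\epsilon k+c_\epsilon t.
\]
Choosing $k$, $\epsilon$ and $t$ in this order, we see that $(\nabla u_j)$ is a Cauchy sequence in measure. This gives the first claim.

It follows from \eqref{eq:exponents} that $q-1<\ell(p)$. Fix $\ell\in(q-1,\ell(p))$. By \eqref{eq:young} with $b=1$ and $t=k^{-(1+\ell)/q}$, and by \eqref{eq:weakType},
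\[
\int_{D\cap\{k<|u_j|\le2k\}}|\sigma_{u_j}|\,dx\lesssim tk+t^{1-q}k^{-\ell}\lesssim k^{1-\frac{1+\ell}q}.
\]
The exponent is negative, and $\sigma_{u_j}\chi_{\{|u_j|\le k\}}$ is bounded in $L^{q'}(D)$ for fixed $k$. Thus $(\sigma_{u_j})$ is equi-integrable in $D$. Hence $\sigma_{u_j}\to\sigma_u$ in $L^1_\loc(\Omega)$ and $\mu_u=\mu$.

Finally, let $\eta\in C_0^\infty(\Omega)$ with $0\le\eta\le1$. The test function $(1-\eta)T_ku_j/k$ and Fatou's lemma give
\[
\frac1k\int(1-\eta)\phi(x,|\nabla T_ku|)\,dx\lesssim\sup_j\int(1-\eta)|g_j|\,dx+\int|\sigma_u||\nabla\eta|\frac{|T_ku|}k\,dx.
\]
The last term tends to zero as $k\to\infty$, so \eqref{eq:tight} follows from tightness.
\end{proof}

\section{The comparison principle}

In this section the assumptions of Theorem~\ref{thm:main} are in force. Given two solutions $u$ and $v$, we take an unbounded supersolution $U$ which dominates both. The proof has three steps. First, the weak Harnack inequality for $U$ provides a class of test functions which need not be constant where $U$ is large. Second, homogeneity shows that the gradients of $u/U$ and $v/U$ are small at most high levels of $U$. Third, we test with a regularization of $(u-v)_+/\max\{U,k\}$.

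We call $U\in\cS$ a \emph{majorant} if $U\ge1$ and $T_kU$ is a supersolution for arbitrarily large $k$. We fix a majorant $U$ and concentric balls $D_i:=iD_1$, $i=1,\dots,4$, where $D_4=D$ is as in Section~\ref{sect:prelim}. Implicit constants may depend on the structure, these balls and the given functions in $\cS$, but not on levels or other parameters chosen in the proofs.

Let $O_k$ be the union of all open balls in $D$ in which $U>k$ almost everywhere, and let $d_k(x):=\dist(x,\Rn\setminus O_k)$. Then $U>k$ almost everywhere in $O_k$, and so
\begin{equation}\label{eq:dk}
k^s\sup d_k^n\lesssim\int_{D\cap\{U>k\}}U^s\,dx\to0\quad\text{as }k\to\infty.
\end{equation}
All levels $k$ are taken so large that $B(x,6d_k(x))\subset D$ for $x\in D_3$. A vector field $\sigma$ is \emph{controlled} if
\[
\int_{\{U\le K\}}\phi^*(x,|\sigma|)\,dx\lesssim K\quad\text{for all }K\ge1.
\]
If $u\in\cS$ and $|u|\le U$, then $\sigma_u$ is controlled.

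\begin{lem}[Hardy-type inequality]\label{lem:hardy}
There are $\kappa>0$ and $L_0>1$ such that $D_3\cap\{U>L_0k\}\subset O_k$ up to a null set and, for $L\ge L_0$ and controlled $\sigma$,
\[
\frac1{Lk}\int_{D_3\cap\{U>Lk\}}\phi\Big(x,\frac{Lk}{d_k}\Big)\,dx+\int_{D_3\cap\{U>Lk\}}\frac{|\sigma|}{d_k}\,dx\lesssim L^{-\kappa}.
\]
\end{lem}

\begin{proof}
Since $U\in L^s(D)$, Theorem~\ref{thm:harnack} holds for the truncations of $U$ with uniform constants, and hence for $U$. Every open ball in $D$ which is not contained in $O_k$ has $\essinf U\le k$. By Lebesgue's differentiation theorem, $U\lesssim k$ almost everywhere in $D_3\setminus O_k$. This is the first claim.

Let $K:=Lk$. We cover $D_3\cap O_k$ with bounded overlap by balls $B=B(x,r)$, where $x\in D_3\cap O_k$ and $r=d_k(x)/2$. Then $d_k\ge r$ in $B$ and $\essinf_{3B}U\le k$. Let $A:=B\cap\{U>K/2\}$ and $\theta:=|A|/|B|$; we may assume that $\theta>0$. The weak Harnack inequality and Chebyshev's inequality give
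\[
\theta\lesssim L^{-\ell_0}\quad\text{and}\quad\theta\lesssim r^{-n}K^{-s}.
\]
We choose $L_0$ so that $\theta\le\frac12$. The function $z:=(T_KU-K/2)_+$ vanishes in $B\setminus A$, and so
\[
z(x)\lesssim\int_A|\nabla z(y)|\,|x-y|^{1-n}\,dy\quad\text{for almost every }x\in B.
\]
The integral of the kernel over $A$ in either variable is at most $C|A|^{1/n}$. Thus Jensen's inequality and Fubini's theorem imply that
\[
\int_A\phi_B^-\Big(\frac z{\theta^{1/n}r}\Big)\,dx\lesssim\int_A\phi_B^-(|\nabla z|)\,dx.
\]
In $\{U>K\}$ we have $z=K/2$. Furthermore, $r^mK/r=r^{n/s}K\lesssim\theta^{-1/s}$. It follows from (aInc)$_p$ and \eqref{eq:A1} that
\[
\int_{B\cap\{U>K\}}\phi\Big(x,\frac K{d_k}\Big)\,dx\lesssim\theta^{\frac pn-\frac{q-p}s}\int_B\phi(x,|\nabla z|)\,dx.
\]
We define $\kappa$ by $\kappa q:=\ell_0(\frac pn-\frac{q-p}s)$; it is positive by \eqref{eq:exponents}. Summing over the balls and using \eqref{eq:energy}, we bound the first term of the claim by $CL^{-\kappa q}$. By \eqref{eq:young} with $t=L^{-\kappa}$,
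\[
\int_{D_3\cap\{K<U\le2K\}}\frac{|\sigma|}{d_k}\,dx\lesssim t+t^{1-q}L^{-\kappa q}\lesssim L^{-\kappa}.
\]
We apply this with $2^jL$ in place of $L$ and sum over $j\ge0$.
\end{proof}

A bounded function $h\in W^{1,\phi}$ with compact support in $D_3$ is \emph{admissible} if $d_k|\nabla h|$ is essentially bounded for some $k$. This is the case, for example, if $h=0$ in $\{U>k\}$.

\begin{lem}\label{lem:test}
Let $\sigma\in L^1_\loc(\Omega)$ be controlled and let $\mu=-\div\sigma$ be a finite measure. If $h$ is admissible, then $\sigma\cdot\nabla h$ is integrable and
\[
\int\sigma\cdot\nabla h\,dx=\lim_{r\to0}\int h_r\,d\mu.
\]
\end{lem}

\begin{proof}
We have $\int\sigma\cdot\nabla h_r\,dx=\int h_r\,d\mu$. In $\{U\le L_0k\}$ we can pass to the limit, since there $\sigma\in L^{\phi^*}$ and $\nabla h_r\to\nabla h$ in $L^\phi$. Moreover, $d_k|\nabla h_r|$ is bounded uniformly in $r$. This follows from the second bound in \eqref{eq:moll} if $r\le d_k(x)/2$, and from the first one otherwise. By Lemma~\ref{lem:hardy}, dominated convergence applies in $\{U>L_0k\}$.
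\end{proof}

The next lemma shows that most of the energy of $U$ lies in the range where (H-$s_*$) can be used. It is not needed if $f$ is homogeneous. The proof is a Lipschitz truncation in the spirit of \cite{AceF84}, with a level that depends on $x$.

\begin{lem}\label{lem:concentration}
Let $\eta\in C_0^\infty(D_3)$ with $0\le\eta\le1$. For every $\epsilon>0$ there are $N$ and $K_0$ such that
\[
\frac1K\int_{\{K<U<2K,\ \delta^m|\nabla U|>N\}}\eta\,\phi(x,|\nabla U|)\,dx\lesssim\epsilon+|\mu_U|(D\setminus E)
\]
for all $K\ge K_0$ and all non-empty compact sets $E\subset D$, where $\delta:=\dist(\cdot,E)$.
\end{lem}

\begin{proof}
It suffices to prove the estimate with the interior of $E$ on the right-hand side, since we can then apply it to closed neighborhoods shrinking to $E$. Below, $K$ is large and all estimates are uniform in $E$. Set
\[
R:=K^{-s/n},\quad z:=T_K((U-K)_+),\quad\zeta:=T_1((2-\delta/R)_+)\quad\text{and}\quad Z:=\zeta z.
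\]
For each fixed $L$, \eqref{eq:dk} gives $d_{2K}\le d_{K/L}\le R$ when $K$ is large. So Lemma~\ref{lem:hardy} implies that
\begin{equation}\label{eq:cutoff}
\frac1K\int_{D_3\cap\{U>K\}}\phi\Big(x,\frac KR\Big)\,dx+\frac1R\int_{D_3\cap\{U>K\}}|\sigma_U|\,dx\to0\quad\text{as }K\to\infty.
\end{equation}
In particular, $\int_{D_3}\phi(x,|\nabla Z|)\,dx\lesssim K$.

Let $M$ be the non-centered maximal operator and $\mathcal M:=M(\chi_{D_3}\phi(\cdot,|\nabla Z|)^{1/p})^p$. In $D\setminus E$ we define $\lambda_j:=2^j(10/\delta)^m\ge1$ and $A_j:=\{\phi(x,\lambda_j)<\mathcal M\}$. By (aInc) and the maximal theorem,
\[
\sum_{j\ge1}\int_{A_j}\phi(x,\lambda_j)\,dx\lesssim\int\mathcal M\,dx\lesssim K.
\]
Given an integer $J$, we choose $j\le J$ for which the summand is at most $CK/J$. We set
\[
\lambda:=\lambda_j,\qquad G:=D\setminus A_j\supset E\qquad\text{and}\qquad\rho:=\min\{\tfrac14\dist(\cdot,G),R\}.
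\]

We claim that
\begin{equation}\label{eq:lipschitz}
|\nabla Z_\rho|\lesssim\lambda\quad\text{almost everywhere in }\supp\eta\setminus E.
\end{equation}
Suppose that $B=B(x,r)\subset D_3$ contains a point $x^*\in G$ and that $\lambda(x)\le(5/r)^m$. Then $r\le\delta(x)/2$, so $x^*\notin E$ and $\lambda(x^*)\lesssim\lambda(x)$. Jensen's inequality and \eqref{eq:A1} give
\[
\phi_B^-\Big(\fint_B|\nabla Z|\,dy\Big)\lesssim\mathcal M(x^*)\lesssim\phi_B^+(\lambda(x))\lesssim\phi_B^-(\lambda(x)).
\]
Thus $\fint_B|\nabla Z|\,dy\lesssim\lambda(x)$. Letting $r\to0$, we obtain \eqref{eq:lipschitz} in $\{\rho=0\}$. Let then $\rho(x)>0$. If $\delta(x)>3R$, then $Z_\rho$ vanishes near $x$. Otherwise $B(x,5\rho(x))$ meets $G$. If $\lambda(x)\le\rho(x)^{-m}$, we use the preceding estimate with $r=5\rho(x)$ and \eqref{eq:moll}. In the remaining case, $|\nabla Z_\rho|\lesssim K/\rho\le\rho^{-m}<\lambda$ at $x$. This proves \eqref{eq:lipschitz}. Since $D\cap\{\rho>0\}\subset A_j$, we conclude that
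\begin{equation}\label{eq:small}
\int_{\supp\eta\cap\{\rho>0\}}\phi(x,|\nabla Z_\rho|)\,dx\lesssim K/J.
\end{equation}

In $O_{2K}$ we have $\nabla z=0$ and $|\nabla Z|\le K/R$. Considering the cases $\rho\le d_{2K}$ and $\rho>d_{2K}$ in \eqref{eq:moll}, we see that $d_{2K}|\nabla Z_\rho|\lesssim K$. Hence $h:=\eta(z-Z_\rho)/K$ is admissible. Moreover, $|h|\le1$ and $h=0$ in $E$. By Lemma~\ref{lem:test},
\[
\int\sigma_U\cdot\nabla h\,dx\le|\mu_U|(D\setminus\operatorname{int}E).
\]
We expand the left-hand side using
\[
\nabla(z-Z_\rho)=(1-\zeta\chi_{\{\rho=0\}})\nabla z-\chi_{\{\rho=0\}}z\nabla\zeta-\chi_{\{\rho>0\}}\nabla Z_\rho.
\]
The term with $\nabla\zeta$ tends to zero by \eqref{eq:cutoff}. So does the term with $\nabla\eta$, since $|z-Z_\rho|/K$ is at most $1$ and its integral over $\supp\eta$ is at most $C|\{U>K\}|$. We split the term with $\nabla Z_\rho$ at the level $U=2LK$. By Lemma~\ref{lem:hardy}, \eqref{eq:young} and \eqref{eq:small}, it is at most
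\[
C\big(L^{-\kappa}+tL+t^{1-q}/J\big).
\]
We choose $L$, $t$, $J$ and $K_0$ in this order, depending on $\epsilon$, and obtain
\[
\frac1K\int\eta\,(1-\zeta\chi_{\{\rho=0\}})\,\phi(x,|\nabla z|)\,dx\lesssim\epsilon+|\mu_U|(D\setminus\operatorname{int}E).
\]
Where the factor in parentheses is less than $\frac12$, we have $\rho=0$, $\zeta>\frac12$ and $\delta<2R$. There $|\nabla z|\le2|\nabla Z|+2R^{-m}$, and so $\delta^m|\nabla z|\le C2^J$ by \eqref{eq:lipschitz}. The claim follows with $N:=C2^J$.
\end{proof}

A non-negative sequence $(b_j)$ \emph{tends to zero in mean} if its arithmetic means tend to zero. For a quantity which depends on a level $k$, this refers to the sequence of large levels $k=2^j$. The test functions in the next proof are a variant of those in the D\'\i az--Sa\'a inequality \cite{DiaS87}. The point is that they are bounded, so that the measures make a bounded contribution however many levels we include.

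\begin{prop}\label{prop:ratio}
Let $u\in\cS$ with $|u|\le U$, and let $w:=u/U$. Then
\[
\frac1k\int_{D_2\cap\{U>k\}}\phi(x,k|\nabla w|)\,dx\to0\quad\text{in mean},
\]
where $\nabla w:=(\nabla u-w\nabla U)/U$.
\end{prop}

\begin{proof}
Fix $\eta\in C_0^\infty(D_3)$ with $\chi_{D_2}\le\eta\le1$. Let $\epsilon\in(0,1)$ and let $N$ be given by Lemma~\ref{lem:concentration}. We first choose a smooth exponent. For rational $P>1$ and $i\in\mathbb N$, let $F_{P,i}$ be the set of $x_0\in D$ such that
\[
\Delta_P(x,\xi)\le\epsilon\quad\text{whenever }x\in D,\ |\xi|\ge i\text{ and }|x-x_0|^m|\xi|<2N.
\]
These sets are relatively closed, and they cover $D$ by (H-$s_*$). Hence there are finitely many disjoint compact sets $E_l\subset F_{P_l,i_l}$ whose union $E\ne\emptyset$ satisfies $|\mu_U|(D\setminus E)<\epsilon$. Let $P:\Rn\to(1,\infty)$ be smooth with $P=P_l$ near $E_l$, and set
\[
e:=f(x,w\nabla U)-|w|^{P(x)-2}w\,\sigma_U.
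\]
We always have $|e|\lesssim|\sigma_U|$. If $\delta^m|\nabla U|\le N$ and $|\nabla U|$ exceeds a constant depending on $\epsilon$, then $x$ is so close to some $E_l$ that $P(x)=P_l$. Since $f$ is odd, we then have $|e|\le\epsilon|\sigma_U|$. Denote $\Gamma_j:=\{2^j<U\le2^{j+1}\}$. By Lemma~\ref{lem:concentration}, $\int_{\Gamma_j}\eta\,\phi^*(x,|e|)\,dx\lesssim\epsilon2^j$ for large $j$. Since $U|\nabla w|\le|\nabla u|+|\nabla U|$, the second inequality in \eqref{eq:young} gives
\begin{equation}\label{eq:error}
\limsup_{j\to\infty}\int_{\Gamma_j}\eta\,|e||\nabla w|\,dx\lesssim\epsilon^{1/p'}.
\end{equation}
If $f$ is homogeneous, we simply take $P$ constant and $e=0$.

Let $S:=T_1((2-U/K)_+)$. The functions $\eta Sw$ and $\eta S|w|^P/P$ are bounded by $1$ and vanish in $\{U\ge2K\}$, so they are admissible. We use the first in the equation for $u$ and the second in the equation for $U$, and subtract. By Lemma~\ref{lem:test}, the measures contribute at most $|\mu_u|(D)+|\mu_U|(D)$. The terms with $\nabla\eta$ and $\nabla P$ are bounded since $\sigma_u,\sigma_U\in L^1(D)$. The terms with $\nabla S$ are at most
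\[
\frac1K\int_{\{U<2K\}}(|\sigma_u|+|\sigma_U|)|\nabla U|\,dx\lesssim1.
\]
Thus, with $C_\epsilon$ independent of $K$,
\[
\int\eta S\,\big(\sigma_u-|w|^{P-2}w\,\sigma_U\big)\cdot\nabla w\,dx\le C_\epsilon.
\]
By the definitions of $e$ and $I$, this implies that
\[
\int_{\{U\le K\}}\eta\,\frac{I(\nabla u,w\nabla U)}U\,dx\le C_\epsilon+\int_{\{U\le2K\}}\eta\,|e||\nabla w|\,dx.
\]
We divide by $\log K$, let $K\to\infty$ using \eqref{eq:error}, and then let $\epsilon\to0$. It follows that $2^{-j}\int_{D_2\cap\Gamma_j}I(\nabla u,w\nabla U)\,dx\to0$ in mean. By \eqref{eq:mono} and \eqref{eq:energy}, the bounded sequence
\[
b_j:=2^{-j}\int_{D_2\cap\Gamma_j}\phi(x,U|\nabla w|)\,dx
\]
also tends to zero in mean. For $k=2^j$, the quantity in the claim is at most $C\sum_{i\ge0}2^{-i(p-1)}b_{j+i}$ by (aInc)$_p$. This completes the proof.
\end{proof}

So far we have not used any relation between the measures.

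\begin{prop}\label{prop:defect}
Let $u,v\in\cS$ satisfy $|u|,|v|\le U$ and $\mu_u\le\mu_v$. Then
\[
\frac1k\int_{D_1\cap\{U\le k,\ u>v\}}I(\nabla u,\nabla v)\,dx\to0\quad\text{in mean}.
\]
\end{prop}

\begin{proof}
Let $\tau:=\sigma_u-\sigma_v$, fix $\eta\in C_0^\infty(D_2)$ with $\chi_{D_1}\le\eta\le1$, and define
\[
z:=\frac{k\,(u-v)_+}{\max\{U,k\}}\qquad\text{and}\qquad\rho:=\tfrac14d_k.
\]
Then $0\le z\le2k$ and $z\in W^{1,\phi}(D)$. Indeed, by (aInc)$_p$ and \eqref{eq:energy}, the set $\{K<U\le2K\}$ with $K\ge k$ contributes at most $Ck^pK^{1-p}$ to the modular of $\nabla z$. The same bound holds for $z\nabla S$, with $S$ from the previous proof. So $zS\to z$ in $W^{1,\phi}(D)$ as $K\to\infty$.

For $x\in O_k$ we have $B(x,\rho(x))\subset O_k$ and, by \eqref{eq:dk}, $k\lesssim\rho(x)^{-n/s}$. Thus \eqref{eq:mollModular} applies in $O_k$, while $\nabla z_\rho=\nabla z$ almost everywhere outside $O_k$. For large $k$ we obtain
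\[
X(k):=\frac1k\int_{\supp\eta\cap\{U>k\}}\phi(x,|\nabla z_\rho|)\,dx\lesssim\frac1k+\frac1k\int_{D_2\cap\{U>k\}}\phi(x,|\nabla z|)\,dx.
\]
In $\{U>k\}$ we have $|\nabla z|\le k|\nabla(u/U)|+k|\nabla(v/U)|$. Hence $X(k)\to0$ in mean by Proposition~\ref{prop:ratio}.

By \eqref{eq:moll}, $d_k|\nabla z_\rho|\lesssim k$. So $h:=\eta z_\rho/k$ is admissible and non-negative, and Lemma~\ref{lem:test} gives $\int\tau\cdot\nabla h\,dx\le0$. Almost everywhere in $\{U\le k\}$ we have $z_\rho=(u-v)_+$ and $\tau\cdot\nabla z_\rho=\chi_{\{u>v\}}I(\nabla u,\nabla v)$. Therefore, for $L\ge L_0$ and $t\in(0,1]$,
\begin{align*}
&\frac1k\int_{\{U\le k,\ u>v\}}\eta\,I(\nabla u,\nabla v)\,dx\\
&\quad\lesssim\int|\tau||\nabla\eta|\frac{z_\rho}k\,dx+\frac1k\int_{\{k<U\le Lk\}}\eta|\tau||\nabla z_\rho|\,dx+\int_{\{U>Lk\}}\eta\frac{|\tau|}{d_k}\,dx\\
&\quad\lesssim\int|\tau||\nabla\eta|\frac{T_kU}k\,dx+tL+t^{1-q}X(k)+L^{-\kappa},
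\end{align*}
by \eqref{eq:young} and Lemma~\ref{lem:hardy}. The last integral tends to zero by dominated convergence. So the upper limit of the means of the left-hand side is at most $C(tL+L^{-\kappa})$. We let $t\to0$ and then $L\to\infty$.
\end{proof}

We can now prove the comparison principle. This last step is of the same kind as the conditional uniqueness results in \cite[Section~10]{DalMOP99}, with Proposition~\ref{prop:defect} replacing the extra assumptions made there.

\begin{thm}\label{thm:comparison}
Let $U$ be a majorant, and let $u,v\in\cS$ satisfy $|u|,|v|\le U$ and $\mu_u\le\mu_v$. Assume that $(T_ku-T_kv)_+\in W_0^{1,\phi}(\Omega)$ for all $k$, and that $u$ and $v$ satisfy \eqref{eq:tight} with $\{u>v\}\setminus F$ in place of $\Omega\setminus F$. Then $u\le v$ almost everywhere.
\end{thm}

\begin{proof}
Let $\tau:=\sigma_u-\sigma_v$ and
\[
Y(k):=\frac1k\int_{\{U\le k,\ u>v\}}\phi^*(x,|\tau|)\,dx.
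\]
A compact set $F\subset\Omega$ can be covered by finitely many balls of type $D_1$. By Proposition~\ref{prop:defect}, \eqref{eq:mono} and \eqref{eq:energy}, the contribution of $F$ to $Y(k)$ tends to zero in mean. The upper limit of the contribution of $\Omega\setminus F$ can be made arbitrarily small, by assumption. Hence $Y(k)\to0$ in mean. From now on, $k\to\infty$ along a sequence for which $Y(k)\to0$.

Let $S:=T_1((2-2U/k)_+)$ and $\psi:=T_1((T_ku-T_kv)_+)$. There are compactly supported Lipschitz functions $0\le\psi_i\le1$ which converge to $\psi$ weakly in $W^{1,\phi}(\Omega)$ and almost everywhere. By a partition of unity and Lemma~\ref{lem:test}, $\int\tau\cdot\nabla(S\psi_i)\,dx\le0$. The integrand vanishes outside $\{U<k\}$, and $\tau\in L^{\phi^*}(\{U<k\})$. So we may let $i\to\infty$ and obtain
\[
\int_{\{0<u-v<1\}}S\,I(\nabla u,\nabla v)\,dx\le\frac2k\int_{\{U<k,\ u>v\}}|\tau||\nabla U|\,dx.
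\]
The right-hand side tends to zero by \eqref{eq:young}, since $Y(k)\to0$. As $S$ increases to $1$, we find that $I(\nabla u,\nabla v)=0$, and hence $\nabla u=\nabla v$, almost everywhere in $\{0<u-v<1\}$. Thus $\nabla(S\psi)=\psi\nabla S$, which tends to zero in $L^1(\Omega)$ by \eqref{eq:energy} and (aInc). The Poincar\'e inequality in $W_0^{1,1}(\Omega)$ gives $S\psi\to0$ in $L^1(\Omega)$. Since $S\psi\to T_1((u-v)_+)$ almost everywhere, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu^{(i)}$ be the mollification with radius $1/i$ of the restriction of $\mu$ to $\{x\in\Omega:\dist(x,\partial\Omega)>2/i\}$. Then $\mu^{(i)}\to\mu$ tightly. By Lemma~\ref{lem:compact}, a solution exists and every solution satisfies the equation in the sense of distributions.

Let $u$ and $v$ be solutions with data $\mu\le\mu'$. Let $u_j$ and $v_j$ be their approximations, with data $g_j$ and $g_j'$. Let $U_j\in W_0^{1,\phi}(\Omega)$ be the weak solution with datum $|g_j|+|g_j'|$. Since $f$ is odd, $|u_j|,|v_j|\le U_j$. A subsequence of these data converges tightly. By Lemma~\ref{lem:compact}, we may assume that $1+U_j\to U\in\cS$ and $\nabla U_j\to\nabla U$ almost everywhere.

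The functions $T_k(1+U_j)$ are supersolutions. If $|\{U=k\}|=0$, then $f(x,\nabla T_k(1+U_j))$ converges to $f(x,\nabla T_kU)$ almost everywhere and weakly in $L^{\phi^*}(\Omega)$. So $T_kU$ is a supersolution, and $U$ is a majorant with $|u|,|v|\le U$. Lemma~\ref{lem:compact} gives the remaining assumptions of Theorem~\ref{thm:comparison}. Hence $u\le v$, which proves (1) and (2).

By uniqueness and Lemma~\ref{lem:compact}, (3) holds when the $\mu_j$ are bounded functions. In general, we can therefore choose $i_j\to\infty$ so that $g_j:=\mu_j^{(i_j)}$ satisfies $u_{g_j}-u_{\mu_j}\to0$ in measure. Since $g_j\to\mu$ tightly, $u_{g_j}\to u_\mu$ in measure, and (3) follows.
\end{proof}

\section{Special cases}\label{sect:special}

We first check \eqref{eq:mono} under the usual ellipticity conditions. Suppose that $f(x,\cdot)$ is $C^1$ away from the origin and that
\[
|\partial_\xi f(x,\xi)|\lesssim\frac{\phi(x,|\xi|)}{|\xi|^2}\lesssim\partial_\xi f(x,\xi)y\cdot y\quad\text{for }|y|=1.
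\]
Let $t:=|\xi|+|\xi'|$ and $\theta:=|\xi-\xi'|/t$. Integration along the segment from $\xi$ to $\xi'$ gives
\[
|f(x,\xi)-f(x,\xi')|\lesssim\theta\,\frac{\phi(x,t)}t\quad\text{and}\quad I(\xi,\xi')\gtrsim\theta^2\phi(x,t).
\]
So the left-hand side of \eqref{eq:mono} is at most $C\theta\phi(x,t)\le(\epsilon+c_\epsilon\theta^2)\phi(x,t)$, and \eqref{eq:mono} follows.

\begin{cor}
Let $p(\cdot)$, $q(\cdot)$ and $a\ge0$ be bounded and locally $\log$-H\"older continuous, with $\inf p>1$ and $\inf q>1$. Let $\phi(x,t)$ be one of
\[
t^{p(x)},\qquad t^{p(x)}\log(e+t),\qquad t^{p(x)}+t^{q(x)},\qquad t^{p(x)}\big(1+a(x)\log(e+t)\big).
\]
Then the conclusions of Theorem~\ref{thm:main} hold for $f(x,\xi):=c(x)\phi(x,|\xi|)\xi/|\xi|^2$, where $c$ is measurable and $\nu\le c\le\Lambda$.
\end{cor}

\begin{proof}
The ellipticity conditions above hold. By $\log$-H\"older continuity, $\phi$ satisfies (A1-$s_*$) locally for every $s>0$. Fix $s<\ell(\min\{\inf p,\inf q\})$. In a small ball, the exponents in (aInc) and (aDec) can be taken so close that \eqref{eq:exponents} holds, except possibly in the third case. In that case, with $P:=\max\{p,q\}$, we have $\phi(x,t)\approx t^{P(x)}$ for $t\ge1$. Then \eqref{eq:A1}, the use of (aInc) in Lemma~\ref{lem:hardy} and the flux estimate in Lemma~\ref{lem:compact}, all of which concern arguments $t\gtrsim1$, hold with the local infimum and supremum of $P$ as exponents. It remains to check Theorem~\ref{thm:harnack} for $U$ near a point where $p\ne q$. Given a small ball $B$ of radius $r$ and $r\le k\le K\le r^{-n/s}$, we rescale $B$ to radius $k/K$ and divide $T_KU$ by $K$. The rescaled growth function $\phi(\cdot,tk/r)/\phi_B^-(k/r)$ satisfies (A0) and (A1-$n$) uniformly. The case $s=\infty$ of the main theorem of \cite{BenHHK21} therefore gives the weak Harnack inequality for $T_KU$ with $K=r^{-n/s}$. Higher levels are controlled by Chebyshev's inequality in $L^s$, and the geometric mean of the two bounds gives the inequality for $U$ with a smaller $\ell_0$.

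Finally, (H-$s_*$) holds with the exponent $\max\{p(x_0),q(x_0)\}$ in the third case and $p(x_0)$ in the other cases.
\end{proof}

Next we compare Definition~\ref{def:solution} with other notions of solution.

\begin{prop}\label{prop:renormalized}
Under the assumptions of Theorem~\ref{thm:main}, let $u$ be finite almost everywhere with $T_ku\in W_0^{1,\phi}(\Omega)$ for $k\in\mathbb N$. If the distributions $\mu_k:=-\div f(x,\nabla T_ku)$ are finite measures which converge to $\mu$ tightly, then $u=u_\mu$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:main}(3), it suffices to show that $T_ku=u_{\mu_k}$. Let $M_k:=|\mu_k|(\Omega)$. By approximation and truncation, $\langle\mu_k,h\rangle\le M_k\|h\|_\infty$ for all bounded $h\in W_0^{1,\phi}(\Omega)$. Since this space is reflexive, the Hahn--Banach theorem gives $g_i\in L^\infty(\Omega)$ with $\|g_i\|_1\le M_k$ and $g_i\to\mu_k$ in the dual norm. The convergence is tight, because $\liminf_i\|g_i\|_{L^1(\Omega')}\ge|\mu_k|(\Omega')$ for every open $\Omega'\Subset\Omega$. By \eqref{eq:mono}, the weak solutions with data $g_i$ converge to $T_ku$ in $W^{1,\phi}_0(\Omega)$, and a subsequence converges almost everywhere.
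\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:pLaplace}]
Theorem~\ref{thm:main} applies with $q=P=p$ and any $s\in(0,\ell(p))$. Write $\mu=\mu_0+\mu_s^+-\mu_s^-$, where $\mu_0$ vanishes on sets of $p$-capacity zero and $\mu_s^\pm$ are concentrated on such a set. By \cite[Definition~2.29 and Theorem~2.33]{DalMOP99}, a renormalized solution has $T_ku\in W_0^{1,p}(\Omega)$ and
\[
-\div f(x,\nabla T_ku)=\chi_{\{|u|<k\}}\mu_0+\lambda_k^+-\lambda_k^-,
\]
where the non-negative measures $\lambda_k^\pm$ converge narrowly to $\mu_s^\pm$. Since $u$ is finite quasieverywhere, the right-hand side converges to $\mu$ tightly. Hence (1) follows from Proposition~\ref{prop:renormalized}.

In (2) we may shrink $\Omega$ and add a constant, so that $u$ and $v$ are superharmonic and at least $1$ in a neighborhood of $\overline\Omega$. Their truncations are supersolutions, and $\sigma_u$ and $\sigma_v$ are locally integrable \cite[Chapter~7]{HeiKM06}. The test functions $\eta(k-T_ku)$ and $\eta(k-T_kv)$, with $\eta=1$ in $\Omega$, give \eqref{eq:energy}. So $u,v\in\cS$. Since $\mu_u\le\mu_v$, the upper Wolff potential estimate for $u$ and the lower one for $v$ \cite[Theorem~1.6]{KilM94} give $u\le Cv$ in $\Omega$ for some $C\ge1$. We apply Theorem~\ref{thm:comparison} with the majorant $U:=Cv$. For superharmonic functions, an inequality which holds almost everywhere holds everywhere.
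\end{proof}

\section{The double phase case and counter-examples}\label{sect:example}

Let $\phi(x,t):=t^p+a(x)t^q$. The counter-example below uses the double cone familiar from Zhikov's work on the Lavrentiev phenomenon \cite{Zhi95}. A point mass at the vertex can be approximated from either cone, and the limit depends on the choice.

\begin{proof}[Proof of Corollary~\ref{cor:doublePhase}]
Suppose first that $q-p<\alpha\frac{p-1}{n-1}$. Since $m=1+\frac ns\to\frac{n-1}{p-1}$ as $s\to\ell(p)$, we can choose $s<\ell(p)$ with $m(q-p)<\alpha$. Then $s>n(q-p)$, so \eqref{eq:exponents} holds. Condition (A1-$s_*$) holds because $r^\alpha t^{q-p}\le1$ for $1\le t\le r^{-m}$, and \eqref{eq:mono} follows from the ellipticity conditions. If $a(x_0)>0$, then (H-$s_*$) holds at $x_0$ with $P=q$. If $a(x_0)=0$ and $|x-x_0|^m|\xi|$ is bounded, then
\[
a(x)|\xi|^{q-p}\lesssim|\xi|^{q-p-\alpha/m}\to0\quad\text{as }|\xi|\to\infty,
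\]
so it holds with $P=p$. Thus Theorem~\ref{thm:main} applies.

Suppose then that $q-p>\alpha\frac{p-1}{n-1}$, and let $\Omega$ be the unit ball. Since $p<n$, we can choose $\beta$ with
\[
\max\{\alpha,\tfrac np(q-p)\}\le\beta<\tfrac{n-1}{p-1}(q-p).
\]
We define
\[
a(x):=(2|x_n|-|x|)_+^\beta\qquad\text{and}\qquad\gamma:=\frac{n-1+\beta}{q-1}.
\]
Then $a\in C^{0,\alpha}(\overline\Omega)$ and $1<\gamma<\frac{n-1}{p-1}$. Condition (A1) holds, since $a(x)\lesssim a(y)+|x-y|^\beta$ and $\beta\ge\frac np(q-p)$.

We construct a barrier. Let $r:=|x|$, fix $N\ge\max\{\gamma,\frac n{q-1}\}$, and set
\[
W_j(x):=\int_r^1t^{-\gamma}\min\{1,jt\}^N\,dt.
\]
This Lipschitz function is $p$-superharmonic, because $r^{n-1}|\nabla W_j|^{p-1}$ is increasing in $r$. By the choice of $\gamma$,
\[
-\div(a|\nabla W_j|^{q-2}\nabla W_j)=a(x/r)\,r^{1-n}\frac d{dr}\min\{1,jr\}^{N(q-1)}=:G_j.
\]
The functions $g_j:=G_j\chi_{\{x_n>0\}}$ are bounded, non-negative and supported in $\{r\le1/j\}$. Their integral $c>0$ does not depend on $j$, so $g_j\to c\delta_0$ tightly. The corresponding weak solutions satisfy
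\[
0\le u_j\le W_j\lesssim r^{1-\gamma}.
\]
By the first part of Lemma~\ref{lem:compact}, a subsequence converges to a solution $u$ with datum $c\delta_0$, and the gradients converge almost everywhere. Outside any ball centered at the origin, the functions $u_j$ are uniformly bounded, so there $\sigma_{u_j}\to\sigma_u$ in $L^1$.

Let $A_t:=\{t<r<2t\}$. The bound on $u_j$ and \eqref{eq:energy} give $\int_{A_t}\phi(x,|\nabla u_j|)\,dx\lesssim t^{1-\gamma}$. Since $|\sigma_{u_j}|\lesssim t^\gamma(\phi(x,|\nabla u_j|)+\phi(x,t^{-\gamma}))$, we get $\int_{A_t}|\sigma_{u_j}|\,dx\lesssim t$. Thus $u$ also satisfies the equation in the sense of distributions.

Let $\psi(x):=\psi_0(x_n/r)$, where $\psi_0$ is smooth and odd with $\psi_0=1$ on $[\frac14,1]$. Let $\eta\in C_0^\infty(B_{1/2})$ be radial with $\eta=1$ in $B_{1/4}$. Since $p<n$ and $q<n+\beta$, we have $\eta\psi\in W_0^{1,\phi}(\Omega)$, as one sees by cutting off near the origin. Moreover, $\psi=1$ where $g_j>0$. Hence
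\[
\int\sigma_{u_j}\cdot\nabla(\eta\psi)\,dx=c\quad\text{for }j\ge4.
\]
The function $u_j$ is $p$-harmonic in $\{|x_n|<r/2\}$, and $\nabla\psi$ is supported in $\{|x_n|\le r/4\}$. The Caccioppoli inequality for $p$-harmonic functions gives
\[
\int_{A_t}|\sigma_{u_j}||\nabla\psi|\,dx\lesssim t^{n-1-\gamma(p-1)}\quad\text{for }t\le\tfrac14,
\]
uniformly in $j$. The exponent is positive, so we can pass to the limit and obtain $\int\sigma_u\cdot\nabla(\eta\psi)\,dx=c$. If $u$ were even in $x_n$, this integral would vanish. Therefore $u$ and its reflection in $\{x_n=0\}$ are different solutions with datum $c\delta_0$.
\end{proof}

Our last example shows that \eqref{eq:mono} cannot be replaced by strict monotonicity.

\begin{prop}\label{prop:strict}
Let $\Omega$ be the unit ball in $\Rn$, $n\ge3$. There is a Carath\'eodory function $f$ which is strictly monotone, satisfies \eqref{eq:growth} with $\phi(x,t)=t^2$ and has $f(x,t\xi)=tf(x,\xi)$ for $t\in\R$, such that \eqref{eq:problem} has infinitely many non-negative renormalized solutions for a point mass.
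\end{prop}

\begin{proof}
Let $r:=|x|$, $y:=r^{2-n}-1$ and $\Theta(y):=2y-\arctan y$. Then $1\le\Theta'\le2$, and
\[
b(x):=\frac{(n-2)^2}{n-1}\,(1+y)^2\,\frac{\Theta''(y)}{\Theta(y)}
\]
is positive and bounded for $0<r<1$. Let $\mathcal N$ be the norm in $\R^2$ whose unit ball consists of the points within distance $1$ of $\{0\}\times[-1,1]$. It is $C^1$ away from the origin, and $\mathcal N(t_1,t_2)=|t_1|$ if $|t_2|\le|t_1|$. We write $\xi=\xi_1\frac xr+\xi^\perp$ with $\xi^\perp\perp x$ and define
\[
f(x,\xi):=\tfrac12\nabla_\xi\big(\mathcal N(\xi_1,|\xi^\perp|)^2+b(x)|\xi^\perp|^2\big).
\]
The function in parentheses is strictly convex, since $b>0$ and the unit sphere of $\mathcal N$ contains no horizontal segment. Thus $f$ has the stated structure. Furthermore, $f(x,\xi)=\xi_1\frac xr+b(x)\xi^\perp$ when $|\xi^\perp|\le|\xi_1|$.

For $|\epsilon|\le\frac14$, let
\[
u^\epsilon:=y+\epsilon\,\Theta(y)\,\frac{x_n}r.
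\]
Then $\partial_ru^\epsilon\le-\frac12r^{1-n}$ and $|(\nabla u^\epsilon)^\perp|\le\frac12r^{1-n}$. So, away from the origin, the equation for $u^\epsilon$ reads
\[
r^{1-n}\partial_r(r^{n-1}\partial_ru^\epsilon)+b\,r^{-2}\Delta_{S^{n-1}}u^\epsilon=0.
\]
This holds by the choice of $b$, since $y$ is harmonic and $\Delta_{S^{n-1}}\frac{x_n}r=-(n-1)\frac{x_n}r$. The function $u^\epsilon$ vanishes on $\partial\Omega$ and tends to infinity at the origin. Its flux through every sphere centered at the origin has size $c:=(n-2)|S^{n-1}|$, independently of $\epsilon$. Hence $-\div f(x,\nabla T_ku^\epsilon)$ is a non-negative surface measure of mass $c$ on $\{u^\epsilon=k\}$. These surfaces shrink to the origin, so the measures converge narrowly to $c\delta_0$. Thus every $u^\epsilon$ is a renormalized solution with datum $c\delta_0$.
\end{proof}

\end{document}
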